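\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\CAT}{CAT}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}

\title[Neck singularities and spaces of spheres]{Mean curvature flow through neck singularities and the contractibility of spaces of spheres}
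\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, in every dimension $n\ge2$, that a compact family of embedded $n$-spheres in $\IR^{n+1}$ is null-homotopic whenever the mean curvature flows of its members have only spherical and neck singularities. No convexity or genericity is assumed, and the null-homotopy preserves symmetries. For $n=2$ the hypothesis always holds. This gives a mean curvature flow proof of the Smale Conjecture and extends it to an equivariant statement.

We also resolve the conjecture of Buzano, Haslhofer and Hershkovits that the space of two-convex embedded spheres is contractible in every dimension. In particular, the space of mean convex spheres in $\IR^3$ is contractible. The same holds for spheres of positive scalar curvature in $\IR^4$. Both main theorems become false if cylinders with arbitrary Euclidean factors are allowed.

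Our method involves no surgery. Using mean convex neighborhoods, we smooth the spacetime tracks of the flows. We then put negatively curved metrics on these tracks and on the regions that they enclose.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A geometric flow that is uniquely determined by its initial condition deforms all members of a family at once. It can therefore be used to study the topology of an entire space of geometric objects. The classical test case is the \emph{Smale Conjecture}, which asserts that the space of embedded $2$-spheres in $\IR^3$ is contractible or, equivalently, that $\Diff(S^3)\simeq O(4)$. It was proved by Hatcher \cite{Hat}, after Cerf \cite{Ce} had computed $\pi_0\Diff(S^3)$. Bamler and Kleiner \cite{BK19} later gave a proof using Ricci flow. Since the conjecture concerns embedded surfaces, the most direct tool ought to be mean curvature flow, and this prospect has been one of the motivations for flowing through singularities.

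The analytic foundations for such an approach are now available. The Mean Convex Neighborhood Conjecture was proved for necks by Choi, Haslhofer, Hershkovits and White \cite{CHH,CHHW}, and for all cylinders by Bamler and Lai \cite{BL}. By work of Hershkovits and White \cite{HW}, it implies that the flow through cylindrical singularities is unique. Due to Brendle \cite{Br} and Bamler and Kleiner \cite{BK23}, the flow of an embedded $2$-sphere has no other singularities.

The topological applications of this theory have so far concerned one flow at a time. Flows with surgery were constructed in \cite{HS,BrH,HK,DH,Sz}. Isotopy theorems under an entropy bound were obtained in \cite{CCMS,DH}. More recently, Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} showed that generic flows with cylindrical singularities have finitely many of them, and Bamler, Schulze and Wang \cite{BSW} constructed a Morse resolution of such flows. The result closest to ours is due to Buzano, Haslhofer and Hershkovits \cite{BHH}. They proved that the space of two-convex embedded spheres in $\IR^{n+1}$ is path-connected, and conjectured that it is contractible.

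Two difficulties arise in passing from a single flow to a family. First, singularities appear, merge and degenerate as the parameter varies, so surgeries cannot be chosen continuously. Second, without mean convexity a neck may pinch on either side of the hypersurface. So the balls bounded by the resulting pieces must sometimes be added and sometimes be subtracted in order to recover the original ball.

In this paper we overcome both difficulties in all dimensions, for families with any number of parameters. We show that a family of spheres whose flows have only spherical and neck singularities is always null-homotopic. We also prove the conjecture of \cite{BHH}. The link between the two results is non-positive curvature.

\subsection{Statement of main results I: Families of flows through necks}
Throughout, $n\ge2$. Let $\EE_n$ be the space of smooth submanifolds of $\IR^{n+1}$ that are diffeomorphic to $S^n$, with the $C^\infty$-topology. For a compact subgroup $G\subset O(n+1)$, let $\EE_n^G\subset\EE_n$ be the subspace of $G$-invariant spheres. The main case is that of the trivial group. By an $(n,j)$-cylinder we mean a round shrinking $\IR^j\times S^{n-j}$, in any position.

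\begin{Definition}
Let $0\le k<n$. A closed embedded hypersurface $M\subset\IR^{n+1}$ has \textbf{type at most $k$} if there is a unit-regular, integral Brakke flow on $[0,\infty)$ starting from $M$ with the following property. At each singular point some tangent flow is a multiplicity one $(n,j)$-cylinder with $j\le k$. If $k=1$, then we say that $M$ has \textbf{neck type.}
\end{Definition}

The singularities need not be isolated or non-degenerate. Our first main result is:

\begin{Theorem}\label{Thm_neck}
Let $S$ be a compact metric space and let $S\to\EE_n^G$, $s\mapsto M^s$, be a continuous map. If every $M^s$ has neck type, then this map is homotopic in $\EE_n^G$ to a constant.
\end{Theorem}

So a compact family of spheres is null-homotopic if and only if it can be deformed to a family of neck type. Since every embedded $2$-sphere has neck type, we obtain:

\begin{Corollary}[Equivariant Smale Conjecture]\label{Cor_Smale}
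For every compact subgroup $G\subset O(3)$, the space of $G$-invariant embedded $2$-spheres in $\IR^3$ is contractible.
\end{Corollary}

For trivial $G$ this is Hatcher's theorem, and only the proof is new. Our proof uses neither \cite{Ce,Hat} nor Ricci flow.

In higher dimensions $\EE_n$ has non-trivial topology, and Theorem~\ref{Thm_neck} shows that this topology forces other singularities. For example, Watanabe's disproof of the $4$-dimensional Smale Conjecture \cite{Wa} has the following consequence.

\begin{Corollary}\label{Cor_Wat}
There is a map $S^2\to\EE_3$ such that the image of every homotopic map contains a sphere that does not have neck type.
\end{Corollary}

\subsection{Statement of main results II: Contractibility under curvature conditions}
We denote the principal curvatures of a closed, connected, embedded hypersurface by $\kappa_1\le\ldots\le\kappa_n$. The sign is chosen so that they are positive on a round sphere. The hypersurface is \emph{$q$-convex} if $\kappa_1+\ldots+\kappa_q>0$. Our argument applies to the following class of conditions.

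\begin{Definition}
A \textbf{neck cone} is a non-empty, open, permutation invariant cone $\Gamma\subset\IR^n$ such that $\Gamma+[0,\infty)^n\subset\Gamma$ and such that each element of $\Gamma$ has at most one non-positive entry. A hypersurface is \textbf{$\Gamma$-convex} if $(\kappa_1,\ldots,\kappa_n)\in\Gamma$ at every point.
\end{Definition}

We do not assume that $\Gamma$ is convex. The largest neck cone corresponds to the condition $\kappa_2>0$.

\begin{Theorem}\label{Thm_contr}
For every neck cone $\Gamma$ and every compact subgroup $G\subset O(n+1)$, the space of $\Gamma$-convex spheres in $\EE_n^G$ is contractible.
\end{Theorem}

\begin{Corollary}\label{Cor_BHH}
The following spaces are contractible:
\begin{enumerate}[label=(\alph*)]
\item The space of two-convex embedded spheres in $\IR^{n+1}$, for every $n\ge2$.
\item The space of mean convex embedded spheres in $\IR^3$.
\item The space of embedded $3$-spheres in $\IR^4$ with positive scalar curvature.
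\end{enumerate}
\end{Corollary}

Assertion~(a) is the conjecture of \cite{BHH}. Assertion~(b) is its case $n=2$. It is not a formal consequence of Hatcher's theorem, because the contraction has to preserve mean convexity.

Lastly, we observe that some restriction on the Euclidean factor is necessary in both theorems. This is a simple consequence of known facts about exotic disk bundles.

\begin{Theorem}\label{Thm_fail}
For every $i\ge1$ there is an integer $q$ such that for all $n\ge q$ there is a family of $q$-convex spheres $S^{4i}\to\EE_n$ that is not null-homotopic in $\EE_n$.
\end{Theorem}

So for large $n$ the space of mean convex spheres is not contractible. Mean convex hypersurfaces have type at most $n-1$ by \cite{W03,W15}, so Theorem~\ref{Thm_neck} also does not extend to arbitrary cylindrical singularities. We do not determine the smallest $q$ for which contractibility fails. In particular, we leave open the case of mean convex spheres in $\IR^4$.

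\subsection{Structure of the paper and overview of the proof}
Let $K^s$ be the compact domain bounded by $M^s$. To prove Theorem~\ref{Thm_neck}, it suffices to identify the domains $K^s$, continuously in $s$, with star-shaped domains in the fibers of a vector bundle. We call such a family \emph{linear.} We never attempt to reassemble $K^s$ from the pieces produced by the flow. Instead, we study two manifolds in spacetime.

The first, $W^s$, is a smoothing of the spacetime track of the flow. It is an $(n+1)$-manifold with boundary $M^s$. Near a singular point, the track is the graph of an arrival time function. The classification of ancient cylindrical flows implies that the Hessian of this function has negative trace on every $2$-plane. This is a family of linear inequalities, so it is preserved by convolution. We can therefore smooth all tracks simultaneously, without resolving the structure of their singular sets.

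The second, $Y^s$, is the $(n+2)$-dimensional region enclosed by $W^s$ and the initial domain, so
\begin{equation}\label{eq_decomp}
\partial Y^s\cong W^s\cup_{M^s}K^s.
\end{equation}
Both manifolds carry functions whose Hessians have positive trace on every $2$-plane at every critical point. On $W^s$ all singularities contribute to the critical points, regardless of the side on which they occur. On $Y^s$ only those at which the enclosed region collapses contribute.

A conformal change turns any such function into a metric of negative curvature with convex boundary. So the exponential map shows that $(W^s)$ and $(Y^s)$ are linear. Then \eqref{eq_decomp} exhibits $K^s$ as the complement of a linear ball in a linear sphere, and such a complement is again linear. This one step replaces all additions and subtractions of balls.

The proof of Theorem~\ref{Thm_contr} does not use the flow. In this case the length metric of $K^s$ itself is $\CAT(0)$. We contract $K^s$ through its intrinsic distance balls, and we show that these can be smoothed within the class of $\Gamma$-convex domains.

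Several ingredients have precedents. White \cite{W95} studied topological change by means of regions in spacetime. Colding and Minicozzi \cite{CM} analyzed the Hessian of the arrival time of a mean convex flow. The cancellation of handles of index $0$ and $1$ in families is a classical theme of pseudo-isotopy theory \cite{HaWa}. The idea of trivializing bundles by fiberwise negative curvature appears in work of Farrell and Gogolev \cite{FG}. The relation between the condition $\kappa_2\ge0$ and non-positive curvature is due to Gromov \cite{Gr} and Alexander, Berg and Bishop \cite{ABB93}.

Section~\ref{sec_prelim} states the known results that we use. In Section~\ref{sec_tracks} we construct $W^s$ and $Y^s$. This step works for cylindrical singularities of every type. Section~\ref{sec_linear} contains the criterion for linearity. The results of the previous two subsections are proved in Sections~\ref{sec_I} and~\ref{sec_II}.

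\section{Preliminaries}\label{sec_prelim}

\subsection{Families}
Fix a compact metric space $S$ and a compact subgroup $G\subset O(n+1)$. A \textbf{family of manifolds} $(X^s)_{s\in S}$ is a fiber bundle over $S$ whose fibers are compact smooth manifolds, possibly with boundary, and whose structure group is the diffeomorphism group of the fiber. For instance, compact submanifolds of a Euclidean space that depend continuously on $s$ in the $C^\infty$-topology form a family. Unless stated otherwise, functions, metrics and maps on a family are smooth along the fibers, and all their fiberwise derivatives are continuous in $s$. Since $S$ is compact, small and large constants can be chosen independently of $s$.

The group $G$ acts on each fiber of every family that we consider. It acts trivially on $S$ and on the time coordinate. Functions and metrics are understood to be invariant, and isomorphisms of families to be equivariant. Attaching a collar $\partial X^s\times[0,1]$ does not change the isomorphism class of a family. This can be seen using the flow of an invariant vector field transverse to the boundary.

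A quadratic form $B$ on a Euclidean space is called \textbf{$q$-positive} if $\tr_PB>0$ for every $q$-dimensional subspace $P$. Equivalently, the sum of its $q$ smallest eigenvalues is positive.

\begin{Definition}
A function $f$ on a compact Riemannian manifold $X$ is \textbf{$q$-adapted} if its outward normal derivative is positive on $\partial X$ and if $\nabla^2f$ is $q$-positive at every critical point of $f$.
\end{Definition}

We will also use that the compact domain bounded by any $M\in\EE_n$ is simply connected. This follows from van Kampen's theorem, applied to the two sides of $M$.

\subsection{Flows with cylindrical singularities}
We write $\spt\MM\subset\IR^{n+1}\times\IR$ for the spacetime support of a Brakke flow $\MM$. We will use the following standard facts about unit-regular, integral Brakke flows with bounded area ratios \cite{Il,W05,SW}. Every sequence of such flows has a subsequence that converges to a flow of the same kind. Limits of points of the supports lie in the support of the limit. The convergence is smooth near each regular point of the limit. Moreover, if all singularities are modeled on $(n,j)$-cylinders with $j\le k$, then the singular set has parabolic Hausdorff dimension at most $k$ \cite{W97}.

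An ancient flow is \emph{asymptotically $(n,j)$-cylindrical} if its tangent flow at infinity is a multiplicity one $(n,j)$-cylinder. We denote by $\mathcal A_k$ the class of all such flows with $j\le k$. A point $x_0$ is the \emph{center of an $(n,j,\delta)$-neck at time $t_1$ and scale $r$} if the time-slice at $t_1$, centered at $x_0$ and rescaled by $r^{-1}$, is $\delta$-close in $C^{[1/\delta]}$, on the ball of radius $\delta^{-1}$, to a rotation of $\IR^j\times S^{n-j}(\sqrt{2(n-j)})$.

\begin{Theorem}[{\cite[Theorems 1.2, 1.3, 1.10, 1.15 and Lemma 6.7]{BL}}]\label{Thm_BL}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Every flow in $\mathcal A_k$ is smooth, convex and non-collapsed before its extinction time. Its curvature is bounded on $(-\infty,T]$ for every earlier time $T$.
\item Consider a sequence of flows in $\mathcal A_k$ for which the origin is a regular point with mean curvature $H=1$. Then a subsequence converges to a flow in $\mathcal A_k$, and the convergence is smooth near the origin.
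\item For every $\eps\in(0,\frac12)$ there is a $\delta>0$ with the following property. Suppose that $x_0$ is the center of an $(n,j,\delta)$-neck, at time $t_1$ and scale $r$, of a unit-regular, integral Brakke flow $\MM$ on $[0,\infty)$. Then
\[\spt\MM\cap\big(B(x_0,r)\times[t_1,t_1+\eps^{-1}r^2]\big)\]
is the graph $\{t=u(x)\}$ of a continuous function $u$ on $B(x_0,r)$. At each regular point of this graph we have $H\ne0$. After rescaling by $|H|$ about this point, the flow is $\eps$-close in $C^{[1/\eps]}$, on a ball of radius $\eps^{-1}$, to a flow in $\mathcal A_j$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[{\cite[Corollary 1.16]{BL}, \cite{HW}; see \cite{CHH,CHHW} for $k=1$}]\label{Thm_unique}
If $M$ has type at most $k$ for some $k<n$, then there is only one unit-regular, integral Brakke flow starting from $M$.
\end{Theorem}

\begin{Theorem}[{\cite{BK23,Br,CHH}; see also \cite[Section 3]{Has}}]\label{Thm_two}
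Every embedded $2$-sphere in $\IR^3$ has neck type.
\end{Theorem}

\subsection{Non-positive curvature}
We refer to \cite{BrHa} for the following facts. A compact, simply connected length space that is locally $\CAT(0)$ is globally $\CAT(0)$. In such a space any two points are joined by a unique shortest path, and every local geodesic is a shortest path. For every point $p$ and every unit speed geodesic $\gamma$, the function
\begin{equation}\label{eq_CAT}
l\longmapsto d^2(p,\gamma(l))-l^2
\end{equation}
is convex. There is a unique point that minimizes the maximal distance to the other points, called the \emph{circumcenter.} By uniqueness, it is fixed by all isometries and depends continuously on the space.

\begin{Theorem}[\cite{ABB87,ABB93}]\label{Thm_ABB}
Let $K\subset\IR^{n+1}$ be a compact smooth domain, equipped with its length metric.
\begin{enumerate}[label=(\alph*)]
\item Unit speed shortest paths in $K$ are of class $C^{1,1}$, and their acceleration is bounded by $\max_{\partial K}\max_i|\kappa_i|$.
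\item If $\kappa_2\ge0$ on $\partial K$, then $K$ is locally $\CAT(0)$.
\end{enumerate}
\end{Theorem}

\section{Smoothing the spacetime tracks}\label{sec_tracks}

\subsection{Overview and main result}
The following proposition contains everything that we need from the flow. In this section the hypersurfaces need not be spheres.

\begin{Proposition}\label{Prop_tracks}
Let $(M^s)_{s\in S}$ be a family of closed, connected, $G$-invariant hypersurfaces in $\IR^{n+1}$ of type at most $k$, bounding compact domains $K^s$. Then there is a family of compact smooth domains $Y^s\subset\IR^{n+1}\times\IR$ such that
\[W^s:=\partial Y^s\cap\{t\ge0\},\qquad L^s:=\partial Y^s\cap\{t\le0\}\]
are families of manifolds with common boundary $M^s\times\{0\}$, and such that the following is true:
\begin{enumerate}[label=(\alph*)]
\item The families $(L^s)$ and $(K^s)$ are isomorphic.
\item The function $-t$ is $(k+1)$-adapted on $W^s$, for the induced metric.
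\item There is a function on the family $(Y^s)$ that is $(k+1)$-adapted on each fiber, for the Euclidean metric.
\end{enumerate}
\end{Proposition}

We first bound the Hessian of the arrival time. We then construct $W^s$ by convolution, and finally we construct $Y^s$.

\subsection{The Hessian of the arrival time}
Consider a smooth flow with $H>0$, moving in the direction of the unit normal $\nu$. Its track is locally the graph of an arrival time $u$ with $\nabla u=H^{-1}\nu$. Set $B:=-\nabla^2u$. Differentiation gives, for tangent vectors $v,w$,
\begin{equation}\label{eq_B}
B(v,w)=\frac{A(v,w)}{H},\qquad B(\nu,v)=\frac{\nabla_vH}{H^2},\qquad
B(\nu,\nu)=\frac{\partial_tH}{H^3},
\end{equation}
where $\partial_tH=\triangle H+|A|^2H$. So $B$ is invariant under parabolic rescaling and depends on only four derivatives of the time-slice.

\begin{Lemma}\label{Lem_model}
There are constants $c,C>0$, depending only on $n$, such that at every regular point of every flow in $\mathcal A_k$ we have $|B|\le C$ and $\tr_PB\ge c$ for all $(k+1)$-planes $P\subset\IR^{n+1}$.
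\end{Lemma}

\begin{proof}
By scaling invariance and Theorem~\ref{Thm_BL}(b), it is enough to show that $B$ is $(k+1)$-positive at each regular point. By \eqref{eq_B},
\[H^3B\big(\nu+H^{-1}v,\nu+H^{-1}v\big)=\partial_tH+2\nabla_vH+A(v,v).\]
The right-hand side is non-negative by Hamilton's Harnack inequality \cite{Ham} for ancient convex flows. So $B\ge0$, and it remains to show that $\dim\ker B\le k$.

Suppose that $\dim\ker B\ge k+1$ at some point. Intersecting with the tangent space, we find that $\dim\ker A\ge k$ there. By the strong maximum principle, the flow splits off a factor $\IR^k$ up to that time. Its tangent flow at infinity must then be an $(n,k)$-cylinder. Hence the other factor is an ancient convex flow whose tangent flow at infinity is a round sphere. Such a flow is itself a round shrinking sphere, because pinching of the principal curvatures is preserved \cite{Hu}. So the flow is a round $(n,k)$-cylinder. In this case
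\[u=\textnormal{const}-\frac{|y|^2}{2(n-k)},\qquad y\in\IR^{n-k+1},\]
and $\dim\ker B=k$. This is a contradiction.
\end{proof}

Now let $(M^s)$ be as in Proposition~\ref{Prop_tracks}, and let $\MM^s$ be the corresponding flows. By Theorem~\ref{Thm_unique}, each $\MM^s$ is $G$-invariant. By the same theorem and compactness, $s_i\to s$ implies $\MM^{s_i}\to\MM^s$. All these flows lie inside one large shrinking sphere. It follows that
\[\ZZ:=\{(s,x,t)\;:\;(x,t)\in\spt\MM^s\}\]
is compact. It also follows that the subset $\ZZ^{\sing}$ of singular points is closed, and that near any other point the flows depend continuously on $s$ in the smooth topology. Fix $\tau>0$ such that all flows are smooth on $[0,2\tau]$.

Let $\UU\subset\ZZ\cap\{t>\tau\}$ be the set of points that have an open neighborhood $S'\times B'\times I$ in which $\ZZ$ is the graph of a continuous function $u:S'\times B'\to I$ with the following properties:
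\begin{enumerate}[label=(\roman*)]
\item At regular points $u^s:=u(s,\cdot)$ is smooth and $\nabla u^s\ne0$.
\item Each $u^s$ is locally $C^{1,1}$, and almost everywhere
\begin{equation}\label{eq_trace}
\tr_P\nabla^2u^s\le-c/2\qquad\text{for all $(k+1)$-planes $P$.}
\end{equation}
\end{enumerate}
Here $c$ is the constant from Lemma~\ref{Lem_model}. The set $\UU$ is open in $\ZZ$ and $G$-invariant.

\begin{Lemma}\label{Lem_U}
We have $\ZZ^{\sing}\subset\UU$.
\end{Lemma}

\begin{proof}
Let $(s_0,x_0,t_0)\in\ZZ^{\sing}$. Let $\eps>0$ be small, and choose $\delta$ according to Theorem~\ref{Thm_BL}(c). For a suitable small $r>0$ and some $j\le k$, the point $x_0$ is the center of an $(n,j,\delta/2)$-neck of $\MM^{s_0}$ at time $t_1:=t_0-r^2>\tau$ and scale $r$. It is then the center of an $(n,j,\delta)$-neck of $\MM^s$ for all $s$ in a neighborhood $S'$ of $s_0$.

Theorem~\ref{Thm_BL}(c) provides functions $u^s:B(x_0,r)\to[t_1,t_1+\eps^{-1}r^2]$ that satisfy~(i). Since $\ZZ$ is closed, the function $u(s,x):=u^s(x)$ has a closed graph and is therefore continuous. After shrinking its domain to a neighborhood $S'\times B'$ of $(s_0,x_0)$, with $B'$ a ball, we may assume that it takes values in $I:=(t_1,t_1+\eps^{-1}r^2)$.

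If $\eps$ is small enough, then \eqref{eq_B}, Lemma~\ref{Lem_model} and Theorem~\ref{Thm_BL}(b) show that \eqref{eq_trace} and $|\nabla^2u^s|\le2C$ hold at all regular points. The remaining points form a closed subset of $B'$ of Hausdorff dimension at most $k\le n-1$. So in any given direction almost every line misses this subset. Integration along such lines gives
\[|u^s(x+h)+u^s(x-h)-2u^s(x)|\le2C|h|^2.\]
By continuity, this bound holds whenever $x\pm h\in B'$. So $u^s$ is locally $C^{1,1}$, and (ii) follows.
\end{proof}

\subsection{Construction of the smooth tracks}
We use $(s,x)$ as local coordinates on $\UU$. Choose a compactly supported function $\chi:\UU\to[0,1]$ that is smooth in $x$ and equal to $1$ near $\ZZ^{\sing}$. By averaging, we may assume that $\chi$ is $G$-invariant.

By compactness, there are $\eta,\sigma_0>0$ such that the following holds for every $z=(s,x,t)$ in a neighborhood of the support of $\chi$. The set
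\begin{equation}\label{eq_box}
\spt\MM^s\cap\big(B(x,\sigma_0)\times(t-\eta,t+\eta)\big)
\end{equation}
is the graph of a function $u_z$ on $B(x,\sigma_0)$ that satisfies (i) and (ii). Let $\phi_\sigma\ge0$ be a radial mollifier on $\IR^{n+1}$ supported in $B(0,\sigma)$, where $\sigma<\sigma_0$. Define
\[\Psi(z):=\Big(s,\;x,\;t+\chi(z)\big((u_z*\phi_\sigma)(x)-t\big)\Big),\]
and set $\Psi(z):=z$ outside the support of $\chi$. This is a continuous equivariant map on $\ZZ$. Let $W^s$ be the fiber of $\Psi(\ZZ)$ over $s$.

\begin{Lemma}\label{Lem_W}
If $\sigma$ is small, then $(W^s)$ is a family of smooth embedded hypersurfaces with boundary $M^s\times\{0\}$, on which $-t$ is $(k+1)$-adapted.
\end{Lemma}

\begin{proof}
For small $\sigma$, the map $\Psi$ moves points by less than $\eta/2$, and it maps $\{t>\tau\}$ into itself. Suppose that $\Psi(z)=\Psi(z')$ and $\chi(z)\ne0$. Then $z'$ has the same coordinates $(s,x)$ as $z$ and lies in the graph \eqref{eq_box}, so $z'=z$. Hence $\Psi$ is injective. Since $\ZZ$ is compact, $\Psi$ is a homeomorphism onto its image, so smoothness can be checked locally on $\ZZ$.

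Outside the support of $\chi$, the set $W^s$ is the track of a smooth flow, and $t$ has no critical points there. This includes a neighborhood of the boundary, where $-t$ increases in the outward direction. Near the support of $\chi$, the set $W^s$ is locally the graph of
\[\widetilde u^s=\chi\,(u^s*\phi_\sigma)+(1-\chi)\,u^s.\]
This function is smooth, and its derivatives are continuous in $s$, because $1-\chi$ vanishes near $\ZZ^{\sing}$.

Let $\UU_1$ be the interior of $\{\chi=1\}$. The complement of $\UU_1$ in the support of $\chi$ is a compact set of regular points. On this set $|\nabla u^s|$ has a positive lower bound, and $\nabla\widetilde u^s\to\nabla u^s$ uniformly as $\sigma\to0$. So for small $\sigma$ all critical points of $t|_{W^s}$ lie in $\Psi(\UU_1)$. At such a point the tangent space is horizontal, and the Hessian of $-t|_{W^s}$ equals $-(\nabla^2u^s)*\phi_\sigma$. This form is $(k+1)$-positive by \eqref{eq_trace}.
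\end{proof}

\subsection{Proof of Proposition~\ref{Prop_tracks}}
\begin{proof}[Proof of Proposition~\ref{Prop_tracks}]
We first close up $W^s$. On $[0,\tau]$ we replace its time-slices $M^s_t$ with $M^s_{\theta(t)}$, where $\theta:[0,\tau]\to[0,\tau]$ is smooth, vanishes near $0$ and equals the identity near $\tau$. This creates no critical points of $t$, and it makes $W^s$ a product near its boundary.

Let $\nu$ now denote the outward unit normal of $M^s$. Let $\eta'>0$ be smaller than the normal injectivity radii of all $M^s$. Choose a smooth regular curve $(a,b):[0,1]\to\IR^2$ from $(0,0)$ to $(\eta',-\eta')$ with $a'\ge0\ge b'$, such that $a=0$ near $0$ and $b=-\eta'$ near $1$. Set
\begin{multline*}
L^s:=\big\{(x-a(l)\nu(x),\,b(l))\;:\;x\in M^s,\ l\in[0,1]\big\}\\
\cup\big\{(x,-\eta')\;:\;x\in K^s,\ d(x,M^s)\ge\eta'\big\}.
\end{multline*}
Both $L^s$ and $K^s$ arise from the same inner parallel domain by attaching a collar. This proves Assertion~(a). The union $W^s\cup L^s$ is a closed smooth hypersurface. By Lemma~\ref{Lem_W}, the function $-t$ has no interior local maximum on $W^s$, so $W^s$ has no closed components. Therefore $W^s\cup L^s$ is connected. Let $Y^s$ be the compact domain that it bounds. Assertion~(b) is now Lemma~\ref{Lem_W}.

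To prove Assertion~(c), consider a point of $\partial Y^s$ at which the outward normal is $\partial_t$. Along $L^s$ the outward normal has non-positive $t$-component, so this point is a critical point of $t|_{W^s}$. Near it, $Y^s$ is the region below the graph of $\widetilde u^s$. So the second fundamental form of $\partial Y^s$ at this point is $-\nabla^2\widetilde u^s$. By \eqref{eq_trace}, the sum of its $k+1$ smallest eigenvalues is at least $c/2$.

Let $\varrho$ be the signed distance to $\partial Y^s$, taken to be negative inside. Let $\vartheta$ be a smooth non-decreasing function of $\varrho$ that equals $\varrho$ near $\partial Y^s$ and equals a negative constant outside a tubular neighborhood. For large $\Lambda$ set
\[f:=-t+\tfrac2\Lambda e^{\Lambda\vartheta},\qquad\text{so that}\qquad\nabla f=-\partial_t+2e^{\Lambda\vartheta}\nabla\vartheta.\]
The outward normal derivative of $f$ is at least $1$.

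At a critical point of $f$ we have $2e^{\Lambda\vartheta}|\nabla\vartheta|=1$. So if $\Lambda$ is large, then this point lies in the region where $\vartheta=\varrho$, and there
\[\varrho=-\Lambda^{-1}\log2,\qquad\nabla\varrho=\partial_t,\qquad\nabla^2f=\nabla^2\varrho+\Lambda\,dt^2.\]
In particular, the outward normal at the nearest boundary point is $\partial_t$. One eigenvalue of $\nabla^2f$ equals $\Lambda$. The others differ by $O(\Lambda^{-1})$ from the principal curvatures at that boundary point. So $\nabla^2f$ is $(k+1)$-positive for large $\Lambda$.
\end{proof}

\section{Linear families of balls}\label{sec_linear}

\subsection{Statement of the main results}
\begin{Definition}
A family $(X^s)$ is \textbf{linear} if it is isomorphic to a family of star-shaped domains
\[D^s=\{rv\;:\;v\in V^s,\ |v|=1,\ 0\le r\le\ell(s,v)\}.\]
Here $V\to S$ is a Euclidean vector bundle with a fiberwise orthogonal $G$-action, and $\ell$ is a positive function on the family of its unit spheres.
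\end{Definition}

The following criterion is the point at which we use that the singularities are necks or spheres.

\begin{Proposition}\label{Prop_linear}
Let $(X^s,g^s)$ be a family of Riemannian manifolds of dimension at least $3$ whose boundaries are connected and simply connected. If the family carries a function that is $2$-adapted on each fiber, then it is linear.
\end{Proposition}

We also need two elementary properties of linear families.

\begin{Lemma}\label{Lem_compl}
Let $(Y^s)$ be a linear family. Let $W^s\subset\partial Y^s$ be a linear family of submanifolds of codimension zero. Then the family $L^s:=\partial Y^s\setminus\Int W^s$ is linear.
\end{Lemma}

\begin{Lemma}\label{Lem_null}
Let $(K^s)$ be a linear family of $G$-invariant domains in $\IR^{n+1}$. Then $s\mapsto\partial K^s$ is homotopic in $\EE_n^G$ to a constant map.
\end{Lemma}

\subsection{Proof of Proposition~\ref{Prop_linear}}
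\begin{proof}[Proof of Proposition~\ref{Prop_linear}]
Let $f$ be the given function. We may assume that $f\ge0$. We omit the index $s$.

\begin{Claim}
$X$ is connected and simply connected.
\end{Claim}

\begin{proof}
This claim concerns a single fiber. So we may perturb $f$ to a Morse function that is still $2$-adapted, ignoring the $G$-action. All its critical points have index at most $1$. The points whose upward gradient lines do not reach $\partial X$ form the union of the descending manifolds, which have dimension at most $1$. The complement of this union deformation retracts onto $\partial X$. Since $\dim X\ge3$, every point and every loop can be moved into this complement.
\end{proof}

\begin{Claim}
Set $\varphi:=e^{\Lambda f}$. If $\Lambda$ is large, then $\widetilde g:=e^{2\varphi}g$ has negative sectional curvature, and $\partial X$ is strictly convex with respect to $\widetilde g$.
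\end{Claim}

\begin{proof}
Let $P$ be a tangent $2$-plane. We write $v^P$ and $v^\perp$ for the components of a vector $v$ tangent and normal to $P$. The formula for a conformal change of the metric reads
\begin{equation}\label{eq_conf}
e^{2\varphi}\sec_{\widetilde g}(P)=\sec_g(P)-\tr_P\nabla^2\varphi-|(\nabla\varphi)^\perp|^2.
\end{equation}
We have $\nabla\varphi=\Lambda\varphi\nabla f$ and $\nabla^2\varphi=\Lambda\varphi(\nabla^2f+\Lambda\,df^2)$. Since $\varphi\ge1$,
\begin{align*}
\tr_P\nabla^2\varphi+|(\nabla\varphi)^\perp|^2
&=\Lambda\varphi\big(\tr_P\nabla^2f+\Lambda|(\nabla f)^P|^2+\Lambda\varphi|(\nabla f)^\perp|^2\big)\\
&\ge\Lambda\varphi\big(\tr_P\nabla^2f+\Lambda|\nabla f|^2\big).
\end{align*}
By compactness, $\tr_P\nabla^2f\ge c'>0$ on a neighborhood of the set of all critical points of the family. Outside this neighborhood $|\nabla f|$ has a positive lower bound. So for large $\Lambda$ the last expression is at least $c'\Lambda$ everywhere. Since $\sec_g$ is bounded, \eqref{eq_conf} is negative for large $\Lambda$.

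The second fundamental form of $\partial X$ for the outward normal $\nu$ changes from $A$ to $e^{\varphi}(A+\Lambda\varphi\,(\partial_\nu f)\,g)$. This is positive definite for large $\Lambda$.
\end{proof}

By the two claims, $(X,\widetilde g)$ is $\CAT(0)$. Its shortest paths are Riemannian geodesics. They meet $\partial X$ at most in their endpoints, and they do so transversally. Let $p$ be the circumcenter of $X$. It is fixed by $G$ and depends continuously on $s$. It lies in the interior, because moving a boundary point slightly inward decreases its maximal distance to the other points.

Let $v\in T_pX$ be a unit vector. The geodesic in the direction $v$ is minimizing for as long as it exists. So it reaches $\partial X$ at a finite time $\ell(s,v)$. By transversality, $\ell$ is smooth in $v$, with derivatives that are continuous in $s$. Since shortest paths are unique, $\exp_p$ maps the star-shaped domain defined by $\ell$ bijectively onto $X$. Since the curvature is negative, this map is a local diffeomorphism. It is equivariant and continuous in $s$, so it is the desired isomorphism, with $V^s:=T_{p(s)}X^s$.
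\end{proof}

\subsection{Proofs of Lemmas~\ref{Lem_compl} and~\ref{Lem_null}}
\begin{proof}[Proof of Lemma~\ref{Lem_compl}]
Using radial projection, we identify $(\partial Y^s)$ with the family of unit spheres of a Euclidean vector bundle. We also identify $(W^s)$ with a family of star-shaped domains. Let $p(s)\in W^s$ be the point corresponding to the origin, and let $\xi$ be the vector field on $W^s$ corresponding to the position vector field.

The field $\xi$ vanishes at $p(s)$, and its linearization there is the identity. So there is a small $r>0$ such that, for all $s$, the closed round ball $B^s\subset\partial Y^s$ of radius $r$ about $p(s)$ lies in $\Int W^s$ and $\xi$ points strictly outward along $\partial B^s$. Every non-constant trajectory of $\xi$ emanates from $p(s)$, crosses $\partial B^s$ exactly once and ends transversally on $\partial W^s$. Hence $W^s\setminus\Int B^s$ is a collar, and $(L^s)$ is isomorphic to $(\partial Y^s\setminus\Int B^s)$. Stereographic projection from $p(s)$ maps the latter family onto a family of round balls in the vector bundle with fibers $p(s)^\perp$.
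\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lem_null}]
Let $\iota^s:D^s\to K^s$ be an isomorphism from a family of star-shaped domains. For $\la\in(0,1]$ set
\[\iota^s_\la(v):=\la^{-1}\big(\iota^s(\la v)-\iota^s(0)\big)+\la\,\iota^s(0).\]
These are equivariant embeddings of $D^s$ into $\IR^{n+1}$. They extend continuously to $\la=0$ by the linear isomorphisms $d\iota^s|_0$. So the given family is homotopic to a family of invariant radial graphs over the unit sphere. We conclude by interpolating linearly between their radial functions and the constant $1$.
\end{proof}

\section{Proofs of the main results I}\label{sec_I}

\begin{proof}[Proof of Theorem~\ref{Thm_neck}]
Apply Proposition~\ref{Prop_tracks} with $k=1$. The manifolds $W^s$ have dimension $n+1\ge3$, and their boundaries are spheres. So $(W^s)$ is linear by Proposition~\ref{Prop_linear}.

The manifold $\partial Y^s$ is obtained by gluing the simply connected manifolds $W^s$ and $L^s\cong K^s$ along a sphere. It is therefore connected and simply connected. A second application of Proposition~\ref{Prop_linear} shows that $(Y^s)$ is linear.

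By Lemma~\ref{Lem_compl}, the family $(L^s)$ is linear, and hence so is $(K^s)$. The theorem now follows from Lemma~\ref{Lem_null}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_Smale}]
By Theorems~\ref{Thm_two} and~\ref{Thm_neck}, every map $S^j\to\EE_2^G$, $j\ge0$, is null-homotopic. So $\EE_2^G$ is weakly contractible. It is a metrizable Fr\'echet manifold, with charts given by invariant normal graphs. It is therefore contractible by \cite{Pa}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_Wat}]
The component of the round sphere in $\EE_3$ is the base of a fibration with total space $\Emb(D^4,\IR^4)\simeq O(4)$ and fiber $\Diff(D^4)$. Since $\Diff(S^3)\simeq O(4)$, the fiber is homotopy equivalent to $O(4)\times\Diff(D^4,\partial)$. So $\pi_2\EE_3\cong\pi_1\Diff(D^4,\partial)$. This group is rationally non-trivial by \cite{Wa}. By Theorem~\ref{Thm_neck}, any representative of a non-zero element has the asserted property.
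\end{proof}

\section{Proofs of the main results II}\label{sec_II}

\subsection{Preparation}
Fix a neck cone $\Gamma$. It contains $(0,\infty)^n$, because every positive vector dominates a small multiple of any element of $\Gamma$. We call a quadratic form on $\IR^{n+1}$ \textbf{admissible} if its $n$ smallest eigenvalues form an element of $\Gamma$.

\begin{Lemma}\label{Lem_adm}
Positive definite forms are admissible. Admissibility is preserved under multiplication by positive numbers and under addition of non-negative definite forms. Moreover, suppose that $\{F\le0\}$ is a compact domain and that, along $\{F=0\}$, the function $F$ is smooth, $\nabla F\ne0$ and $\nabla^2F$ is admissible. Then $\{F=0\}$ is $\Gamma$-convex.
\end{Lemma}

\begin{proof}
The first two statements follow from the monotonicity of eigenvalues and the properties of $\Gamma$. The second fundamental form of $\{F=0\}$ is the restriction of $|\nabla F|^{-1}\nabla^2F$ to a hyperplane. By Cauchy's interlacing theorem, the $i$-th smallest eigenvalue of this restriction is at least the $i$-th smallest eigenvalue of the full form.
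\end{proof}

We will round corners using a regularized maximum. For every $\eps>0$ there is a smooth convex function $m_\eps:\IR^2\to\IR$ with the following properties:
\begin{itemize}
\item Its partial derivatives are non-negative and add up to $1$.
\item $\max\{a,b\}\le m_\eps(a,b)\le\max\{a,b\}+\eps$.
\item $m_\eps(a,b)=\max\{a,b\}$ if $|a-b|\ge\eps$.
\end{itemize}
It can be obtained by mollifying the absolute value in $\frac12(a+b+|a-b|)$.

\subsection{Proof of the contractibility theorem}
\begin{proof}[Proof of Theorem~\ref{Thm_contr}]
The space in question is an open subset of the metrizable Fr\'echet manifold $\EE_n^G$. So by \cite{Pa} it suffices to deform any compact family $(M^s)_{s\in S}$ in this space to a constant family. Let $K^s$ be the enclosed domains, and let $\varrho^s$ be the signed distance to $M^s$, taken to be negative inside. We will mostly omit the index $s$.

\medskip
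\textit{Step 1: The intrinsic distance function.}\quad
The domain $K$ is simply connected and satisfies $\kappa_2>0$. So its length metric is $\CAT(0)$ by Theorem~\ref{Thm_ABB}(b). Fix $\eta_0>0$ smaller than all normal injectivity radii. Let $p$ be the point of $\{\varrho\le-\eta_0\}$ closest to the circumcenter of $K$. Then $p$ is fixed by $G$ and depends continuously on $s$.

Let $d:K\to[0,\infty)$ be the intrinsic distance from $p$. For $x\ne p$, let $T(x)$ be the unit tangent vector at $x$ of the shortest path from $p$ to $x$. It exists by Theorem~\ref{Thm_ABB}(a).

\begin{Claim}\label{Cl_d}
The following is true:
\begin{enumerate}[label=(\alph*)]
\item $d^2-|x|^2$ is locally convex on $\Int K$.
\item $d$ and $T$ are continuous in $(s,x)$ wherever they are defined, including at boundary points.
\item $d$ is $C^1$ on $\Int K\setminus\{p\}$, with $\nabla d=T$.
\item $\langle T,\nabla\varrho\rangle\ge0$ on $\partial K$.
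\end{enumerate}
\end{Claim}

\begin{proof}
Line segments in $K$ are geodesics, so Assertion~(a) follows from the convexity of \eqref{eq_CAT}.

If $s_i\to s$, then there are diffeomorphisms $K^s\to K^{s_i}$ that converge smoothly to the identity. This implies the continuity of $d$. Suppose in addition that $x_i\to x\ne p(s)$. By Theorem~\ref{Thm_ABB}(a), the shortest paths from $p(s_i)$ to $x_i$ subconverge in $C^1$ to a shortest path from $p(s)$ to $x$. Since this path is unique, Assertion~(b) follows.

The function $d$ is locally $1$-Lipschitz on $\Int K$, and it increases at unit speed along shortest paths from $p$. So $\nabla d=T$ wherever $d$ is differentiable. Together with Assertion~(b), this implies Assertion~(c).

Finally, along a shortest path ending on $\partial K$ we have $\varrho\le0$, with equality at the endpoint. This gives Assertion~(d).
\end{proof}

\textit{Step 2: Two defining functions.}\quad
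Choose $\eta\in(0,\eta_0/2)$ so small that the hypersurfaces $\{\varrho=-l\}$, $0\le l\le\eta$, are $\Gamma$-convex. By Claim~\ref{Cl_d}, we can also arrange that
\begin{equation}\label{eq_angle}
\langle T,\nabla\varrho\rangle\ge-\tfrac12\qquad\text{on the collar }N:=\{-\eta\le\varrho\le0\}.
\end{equation}
We first deform $M$ through parallel hypersurfaces to $M':=\{\varrho=-\eta/2\}$.

Let $\Lambda>0$ be larger than all principal curvatures of the level sets of $\varrho$ in $N$, and set
\[h:=e^{\Lambda(\varrho+\eta/2)}-1.\]
Then $M'=\{h=0\}$. On $N$ the function $h$ is smooth, and $\nabla^2h$ is a positive multiple of $\nabla^2\varrho+\Lambda\,d\varrho^2$. So $\nabla^2h$ is admissible there. On $K\setminus N$ we have $h\le-h_0$, where $h_0:=1-e^{-\Lambda\eta/2}>0$.

Next, let $K':=\{\varrho\le-\eta/4\}$ and $r:=\eta_0/8$, so that $B(p,4r)\subset K\setminus N$. For small $\sigma>0$ define
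\[\psi:=d^2*\phi_\sigma\qquad\text{on }K',\]
where $\phi_\sigma$ is again a radial mollifier. By Claim~\ref{Cl_d}(a), the Hessian of $\psi$ is positive definite, and $\psi\ge d^2\ge|x-p|^2$. On $B(p,3r)$ we have $\psi=|x-p|^2+c_\sigma$ for a constant $c_\sigma$. We take $\sigma$ so small that $c_\sigma<r^2$.

By Claim~\ref{Cl_d}(b) and (c), we have $\nabla\psi\to2d\,T$ uniformly on $K'\setminus B(p,r)$ as $\sigma\to0$. So by \eqref{eq_angle} we can fix $\sigma$ such that
\begin{equation}\label{eq_nonvan}
\nabla\psi\ne0\ \text{ on }K'\setminus B(p,r),\qquad
\langle\nabla\psi,\nabla\varrho\rangle>-|\nabla\psi|\ \text{ on }K'\cap N.
\end{equation}

\medskip
\textit{Step 3: The contraction.}\quad
Fix $\eps>0$ with $2\eps<\min\{h_0,r^2\}$. Let $\la_0:=4r^2+c_\sigma$, and choose $\la_1>\la_0$ such that $\psi\le\la_1-2$ for all $s$. For $\la\in[\la_0,\la_1]$ define
\[F_\la:=m_\eps(h,\psi-\la)\qquad\text{on }K'.\]
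The set $\{F_\la\le0\}$ is contained in $\{h\le0\}$, so it is a compact subset of $\Int K'$.

\begin{Claim}\label{Cl_F}
Near every point of $\{F_\la=0\}$, the function $F_\la$ is smooth. At such a point $\nabla F_\la\ne0$, and $\nabla^2F_\la$ is admissible.
\end{Claim}

\begin{proof}
At such a point we have $\max\{h,\psi-\la\}\ge-\eps$. We distinguish three cases.

If $h<-2\eps$, then $F_\la=\psi-\la$ nearby. The point satisfies $\psi=\la\ge\la_0$, so it lies outside $B(p,r)$. The claim follows from \eqref{eq_nonvan} and the strict convexity of $\psi$.

If $\psi-\la<-2\eps$, then $F_\la=h$ nearby. The point lies on $M'$, and the claim follows from Step~2.

In the remaining case $h\ge-2\eps>-h_0$, so the point lies in the interior of $N$. In particular, it lies outside $B(p,r)$. For some $a\in[0,1]$ we have
\[\nabla F_\la=a\nabla h+(1-a)\nabla\psi,\qquad\nabla^2F_\la\ge a\nabla^2h+(1-a)\nabla^2\psi,\]
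where we have used the convexity of $m_\eps$. By \eqref{eq_nonvan}, the vectors $\nabla h$ and $\nabla\psi$ are non-zero and do not point in opposite directions. So $\nabla F_\la\ne0$. The Hessian is admissible by Lemma~\ref{Lem_adm}.
\end{proof}

By Claim~\ref{Cl_F} and Lemma~\ref{Lem_adm}, the sets $\{F_\la=0\}$ are closed, $G$-invariant, $\Gamma$-convex hypersurfaces. They depend continuously on $(s,\la)$ in the smooth topology.

For $\la=\la_1$ we have $\psi-\la\le-2<h-1$. So $F_{\la_1}=h$, and the hypersurface is $M'$. In particular, all these hypersurfaces are spheres. For $\la=\la_0$, the set $\{F_\la\le0\}$ is contained in $\{\psi\le\la_0\}=\overline{B(p,2r)}$. On this ball $h<-2\eps$, so the zero set of $F_{\la_0}$ is the round sphere $\partial B(p,2r)$.

Finally, we translate $p(s)$ to the origin along a line segment. This preserves $G$-invariance and yields a constant family.
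\end{proof}

\subsection{Proofs of the remaining results}
\begin{proof}[Proof of Corollary~\ref{Cor_BHH}]
The condition $\kappa_1+\kappa_2>0$ defines a neck cone. This gives Assertions~(a) and~(b).

For Assertion~(c), recall that the scalar curvature of a hypersurface equals $H^2-|A|^2$. If it is positive, then $H$ does not vanish. A closed hypersurface has a point at which $H>0$. So positive scalar curvature is equivalent to $H>|A|$. This condition defines an open convex cone whose closure contains $[0,\infty)^3$. The cone is therefore preserved under addition of non-negative vectors. For $n=3$ the condition implies $\kappa_1+\kappa_2=H-\kappa_3>0$. So it defines a neck cone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_fail}]
We use the higher Franz--Reidemeister torsion $\tau_{2i}(E)\in H^{4i}(S^{4i};\IR)$ of a smooth disk bundle $E\to S^{4i}$. It vanishes for trivial bundles. It does not change if $E$ is replaced with a linear disk bundle over $E$, with rounded corners \cite{Ig}. A construction of Hatcher gives a disk bundle $E$ with $\tau_{2i}(E)\ne0$; see \cite{GI}.

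Embed $E$ fiberwise into $S^{4i}\times\IR^d$ for some large $d$, and pass to a tubular neighborhood. We obtain a family of smooth balls $B^s\subset\IR^d$ of codimension zero with non-zero torsion. Write $B^s=\{\vartheta^s\le0\}$. Here $\vartheta^s$ is a smooth function that equals the signed distance near $\partial B^s$, has no other zeros, and satisfies $|\nabla^2\vartheta^s|\le C$.

Set $q:=d+1$. For $n\ge q$ and $\Lambda>dC$ define
\[K^s:=\big\{(x,y)\in\IR^d\times\IR^{n+1-d}\;:\;\vartheta^s(x)+\Lambda|y|^2\le0\big\}.\]
Zero is a regular value of the defining function. The sum of the $q$ smallest eigenvalues of its Hessian is at least $2\Lambda-dC>0$. So $\partial K^s$ is $q$-convex.

The family $(K^s)$ is isomorphic to $(B^s\times D^{n+1-d})$ with rounded corners. Hence the hypersurfaces $\partial K^s$ are spheres, and the torsion of $(K^s)$ is non-zero. A null-homotopy of $s\mapsto\partial K^s$ in $\EE_n$ would trivialize the bundle of enclosed domains, which is impossible.
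\end{proof}

\end{document}
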